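\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Artificial viscosity and De Giorgi's minimization principle for quasilinear wave equations on the positive half-line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the quasilinear wave equation $(E)$: $w_{tt}=\dv DW(\nabla w)$, $t>0$, with smooth compactly supported initial data. Lions' artificial viscosity turns $(E)$ into the Euler--Lagrange equation of a convex functional of the kind proposed by De Giorgi for constructing nonlinear waves. Serra and Tilli proved that in the semilinear case the minimizers converge, along a subsequence, to a solution. They left the quasilinear case open. We settle it in one space dimension for a class of analytic energies that contains every polynomial with $W''>0$. Along a subsequence, the minimizers converge strongly, for all times and for data of any size, to an entropy solution. The proof rests on a compensated compactness theorem which allows the stress $W'$ any finite number of inflection points, whereas DiPerna's theorem allows one. An example shows that in this theorem analyticity cannot be replaced by $C^m$ smoothness. In every dimension we also prove that the whole family of minimizers converges, at the rate $O(\e)$, as long as the solution of $(E)$ stays smooth.

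\medskip
\noindent\textbf{Keywords.} Artificial viscosity, De Giorgi's conjecture, quasilinear wave equation, entropy solution, compensated compactness
\end{abstract}

\section{Introduction}

Let $w_0,w_1\in C_c^\infty(\R^n)$. We study the equation
\begin{equation}\tag{$E$}\label{E}
w_{tt}=\dv DW(\nabla w)\quad\text{in }(0,\infty)\times\R^n,
\end{equation}
with the conditions
\begin{equation}\tag{$B$}\label{B}
w(0)=w_0,\qquad w_t(0)=w_1,
\end{equation}
where

\medskip
\noindent$(H1)$\quad $W\in C^3(\R^n)$, $W(0)=0$, $DW(0)=0$, and for some $\Lambda\ge1$
\[
\Lambda^{-1}(1+|\xi|)^{p-2}I\le D^2W(\xi)\le\Lambda(1+|\xi|)^{p-2}I .
\]
Here $p\ge2$ is arbitrary if $n=1$, and $p=2$ if $n\ge2$.

\medskip
\noindent For $n=1$, \eqref{E} is the equation of one-dimensional elasticity with stress $\sigma=W'$. In that case we shall also use

\medskip
\noindent$(H2)$\quad there is $M\ge0$ such that $u\sigma''(u)\ge0$ for $|u|\ge M$;

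\smallskip
\noindent$(H3)$\quad $\sigma''/\sigma'$ has a bounded holomorphic extension to a strip around $\R$.

\medskip
\noindent Every polynomial with $W''>0$ satisfies $(H1)$--$(H3)$ once an affine function is subtracted. So does $(1+u^2)^{p/2}-1$ for $p\ge2$.

For $0<\e\le1$ let $w_\e$ be the minimizer of
\begin{equation}\label{F}
F_\e(w)=\int_0^\infty\!\!\int_{\R^n}e^{-t/\e}\Big(\frac{\e^2}{2}|w_{tt}|^2+W(\nabla w)\Big)\,dx\,dt
\end{equation}
among the functions in $H^2_{loc}([0,\infty);L^2(\R^n))$ that satisfy \eqref{B}. The question is whether $w_\e$ approaches a solution of \eqref{E}, \eqref{B} as $\e\to0$.

This question has two origins. Lions \cite{Li} approximated an evolution equation $Y'+AY=0$ by the second-order equation $-\e Y''+Y'+AY=0$. Moro\c{s}anu \cite{Mo} solved such equations on the half-line for maximal monotone $A$, and proposed applying the method to nonlinear parabolic and hyperbolic problems. He observed that for a wave equation it produces the fourth-order operator $\e^2\partial_t^4-2\e\partial_t^3+\partial_t^2$. Convergence results for monotone problems followed; see \cite{BM}. They do not apply to \eqref{E}, which is not a monotone evolution and develops shocks.

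The same fourth-order operator appears in the Euler--Lagrange equation of \eqref{F}. De Giorgi \cite{DG} conjectured that solutions of the defocusing semilinear wave equation arise as limits of minimizers of functionals of this type. Serra and Tilli \cite{ST1} proved this up to subsequences; see also Stefanelli \cite{St1} and the survey \cite{St2}. In \cite{ST2} Serra and Tilli treated general energies and obtained limits that satisfy the energy inequality. They identified these limits as solutions when the energy is quadratic in the highest derivatives, and left the quasilinear case open. The difficulty is that passing to the limit in $DW(\nabla w_\e)$ requires strong convergence of the gradients.

For $n=1$ there is a further difficulty, which concerns \eqref{E} itself. Global solutions with large data are obtained by the compensated compactness method of Murat and Tartar \cite{Mu,Ta}. DiPerna \cite{DP} carried it out when $\sigma$ has at most one inflection point. The later work known to us \cite{Se,Lin,Sh,Gr,DST,PT} keeps this restriction. As far as we know, the existence of entropy solutions with large data has been open even for $\sigma'(u)=1+(u^2-1)^2$.

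Our main result is Theorem \ref{main}. For $n=1$ and under $(H1)$--$(H3)$, every sequence of minimizers has a subsequence whose first derivatives converge strongly, and the limit is a global entropy solution. Theorem \ref{young} is the compactness result behind it, and it places no restriction on the number of inflection points. Theorem \ref{rate} holds in every dimension and gives convergence of the whole family, at the rate $O(\e)$, before singularities appear. The last section shows that Theorem \ref{young} fails for stresses of finite smoothness.

The a priori estimates come from the equivalence noted in \cite{Mo}. In the variables $(\nabla w,\,w_t-\e w_{tt})$ the minimizer solves Lions' regularization of a first-order system, and this regularization dissipates every convex entropy. For the compactness theorem we start, as Serre \cite{Se} did, from entropies supported in half-planes. From there on the argument makes no use of genuine nonlinearity. The entropies solve a Dirac system whose potential is proportional to $\sigma''$. A nontrivial Young measure gives a linear relation which says that this potential produces no reflection during some interval. Analyticity extends the relation to the whole line, and Liouville's theorem then forces the potential to vanish. This last step is modelled on Borg-type theorems in inverse spectral theory; see \cite{CG}.

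\section{Some auxiliary results}

Constants $C$ do not depend on $\e$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2(\R^n)$, and put
\[
\|f\|_\e^2=\frac1\e\int_0^\infty e^{-t/\e}\|f(t)\|^2\,dt,\qquad
Kf(t)=\frac1\e\int_t^\infty e^{(t-\tau)/\e}f(\tau)\,d\tau .
\]
Integration by parts gives
\begin{equation}\label{hardy}
\|f\|_\e\le2\e\|f_t\|_\e\qquad\text{if }f(0)=0 .
\end{equation}
Hence the strictly convex functional \eqref{F} has a unique minimizer. We drop the index $\e$ and set
\[
U=\nabla w,\quad V=w_t-\e w_{tt},\quad S=DW(U),\quad Y=(U,V),\quad Y^0=(\nabla w_0,w_1).
\]

\begin{lemma}\label{reg}
Assume $(H1)$. For every $T>0$ we have $Y\in H^2(0,T;L^2)\cap L^2(0,T;H^1)$, and if $n=1$ then $Y$ is bounded on $(0,T)\times\R$. Moreover,
\begin{equation}\label{sys}
U_t-\e U_{tt}=\nabla V,\qquad V_t-\e V_{tt}=\dv S,
\end{equation}
\begin{equation}\label{layer}
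\|U(t)-\nabla w_0\|+\|w_t(t)-w_1\|\le C\e\qquad(0\le t\le\e),
\end{equation}
and there is $t_0\in(0,\e)$ such that
\begin{equation}\label{t0}
\|Y(t_0)-Y^0\|\le C\e,\qquad\|\nabla Y(t_0)\|\le C .
\end{equation}
\end{lemma}

\begin{proof}
Let $g=w_0+tw_1$. Comparison with $g$ gives $\|W(U)^{1/2}\|_\e\le C$. The Euler--Lagrange equation is
\begin{equation}\label{EL}
\e^2(w_{tt},\varphi_{tt})_\e+(S,\nabla\varphi)_\e=0
\end{equation}
for all $\varphi$ with $\varphi(0)=\varphi_t(0)=0$ and $F_\e(\varphi)<\infty$. Take $\varphi=w-g$. The monotonicity of $DW$ and two applications of \eqref{hardy} give
\[
\e^2\|w_{tt}\|_\e^2\le(\dv DW(\nabla g),w-g)_\e\le C\e^2\|w_{tt}\|_\e ,
\]
so $\|w_{tt}\|_\e\le C$.

Next let $D_h$, $|h|\le1$, be a difference quotient in a space direction. Then $D_hS=B_hD_hU$, where $B_h\ge\Lambda^{-1}I$ is a mean value of $D^2W$. Taking $\varphi=-D_{-h}D_h(w-g)$ we get
\[
\e^2\|D_hw_{tt}\|_\e^2+\tfrac12(B_hD_hU,D_hU)_\e\le\tfrac12(B_hD_h\nabla g,D_h\nabla g)_\e .
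\]
The right side is bounded by H\"older's inequality and the bound on $W(U)$, since $|D_h\nabla g|\le C(1+t)$ and $D_h\nabla g$ vanishes outside a fixed compact set in $x$. Together with \eqref{hardy} this yields
\begin{equation}\label{weighted}
\|w_{tt}\|_\e+\e\|U_{tt}\|_\e+\|U_t\|_\e+\|\nabla U\|_\e+\|\nabla V\|_\e\le C .
\end{equation}

For $n=1$ the space $H^2(0,T;L^2)\cap L^2(0,T;H^1)$ embeds in $L^\infty$. This follows from the Fourier transform, because $(1+\tau^4+\xi^2)^{-1}$ is integrable on $\R^2$. So in all cases $D^2W(U)$ is bounded on $(0,T)\times\R^n$, and $\dv S\in L^2(0,T;L^2)$. By \eqref{EL}, $(1-\e\partial_t)^2w_{tt}=\dv S$. This gives $V\in H^2(0,T;L^2)$ and \eqref{sys}, and for $n=1$ the boundedness of $V$. Finally, \eqref{layer} and \eqref{t0} follow from \eqref{weighted} by integrating and averaging over $(0,\e)$.
\end{proof}

Let $\eta_*(Y)=\frac12V^2+W(U)$, and put
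\[
\mathcal E(t)=\int\eta_*(Y)\,dx,\qquad\mathcal E^0=\int\eta_*(Y^0)\,dx,\qquad
\mathcal D(t)=\int D^2\eta_*(Y)Y_t\cdot Y_t\,dx .
\]

\begin{lemma}\label{energy}
Assume $(H1)$. Then $w_t=KV$,
\begin{equation}\label{en}
\mathcal E(t)\le\mathcal E^0+C\e\quad(t\ge t_0),\qquad\|Y(t)-Y^0\|^2\le Ct\quad(t\ge\e),
\end{equation}
\begin{equation}\label{diss}
\int_{2\e}^\infty\Big(\e\,\mathcal D(t)+\frac1\e\|w_t-V\|^2\Big)\,dt\le C .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{sys}, $\mathcal E'-\e\mathcal E''=-\e\mathcal D$, that is, $(e^{-t/\e}\mathcal E')'=e^{-t/\e}\mathcal D\ge0$. If $\mathcal E'$ were positive somewhere, $\mathcal E$ would grow at least like $e^{t/\e}$. This is impossible because $e^{-t/\e}\mathcal E$ is integrable. Hence $\mathcal E'\le0$, and therefore $-\mathcal E'\ge\e K\mathcal D$. Integrating from $t_0$,
\[
\e\int_{t_0}^\infty\big(1-e^{(t_0-t)/\e}\big)\mathcal D(t)\,dt\le\mathcal E(t_0).
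\]
By \eqref{t0}, $\mathcal E(t_0)\le\mathcal E^0+C\e$; for $n=1$ note that \eqref{t0} bounds $Y(t_0)$ in $L^\infty$. This proves the first part of \eqref{en} and the bound on $\mathcal D$.

The difference $w_t-KV$ is $e^{t/\e}$ times a fixed function and has finite norm $\|\cdot\|_\e$, so it vanishes. Thus $w_t-V=\e KV_t$. Since $K$ is a contraction on $L^2(2\e,\infty;L^2)$, \eqref{diss} follows.

The function $y=(V,w_1)$ is bounded and satisfies $y'-\e y''=-(S,\nabla w_1)$. Hence $y'=-K(S,\nabla w_1)$, and $|y'|\le C$ for $t\ge t_0$. Also $\|w_t\|\le C$ for all $t$, by \eqref{layer} and $w_t=KV$. By uniform convexity, for $t\ge\e$,
\[
C^{-1}\|Y(t)-Y^0\|^2\le\mathcal E(t)-\mathcal E^0-(V-w_1,w_1)+(w-w_0,\dv DW(\nabla w_0))\le Ct .\qedhere
\]
\end{proof}

For the rest of this section let $n=1$. Put
\[
c(u)=\sqrt{\sigma'(u)},\qquad z(u)=\int_0^uc(u')\,du' .
\]
An \emph{entropy pair} is a pair $(\eta,q)$ of $C^2$ functions of $(u,v)\in\R^2$ with
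\begin{equation}\label{pair}
q_v=-\eta_u,\qquad q_u=-c^2\eta_v .
\end{equation}
Examples are the constant pairs, $(u,-v)$, $(v,-\sigma)$ and $(\eta_*,-v\sigma)$. By Lemma \ref{reg} and the chain rule,
\begin{equation}\label{balance}
\eta(Y)_t+q(Y)_x=\e\,\eta(Y)_{tt}-\e\,D^2\eta(Y)Y_t\cdot Y_t .
\end{equation}
The next lemma uses the exponential entropies of Dafermos \cite{Da2}.

\begin{lemma}\label{expo}
Assume $(H1)$ and $(H2)$. There is $\delta>0$ such that
\[
\int_{x_0}^{x_0+1}\exp\big(\delta(|V|+|z(U)|)\big)\,dx\le C\qquad\text{for all }t\ge\e,\ x_0\in\R .
\]
\end{lemma}

\begin{proof}
For $k>0$ let $\phi''=k^2c^2\phi$, $\phi(0)=1$, $\phi'(0)=0$. The function $\theta=\phi'/(k\phi)$ has the sign of $u$ and satisfies $\theta'=k(c^2-\theta^2)$. Hence $|\theta|\le k|\sigma|$, and we can fix $k$ so that $|\theta|\le c$ on $[-M,M]$. Outside this interval $c$ increases with $|u|$, while $|\theta|$ decreases with $|u|$ wherever it exceeds $c$. So $|\theta|\le c$ on $\R$. It follows that the entropy pair
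\[
\eta=\phi(u)\cosh kv-1,\qquad q=-\theta(u)\phi(u)\sinh kv
\]
has $\eta$ convex, since $\eta_{uu}=c^2\eta_{vv}$ and $|\eta_{uv}|\le c\,\eta_{vv}$. Both $\eta$ and $q$ vanish to second order at the origin. Further, $c-|\theta|\le(c^2-\theta^2)/\min c=\theta'/(k\min c)$. Integration gives
\begin{equation}\label{phi}
k|z|-c/\min c\le\log\phi\le k|z| .
\end{equation}
As $c=o(|z|)$ at infinity, it suffices to bound $N(t)=\int\eta(Y)\,dx$ for $t\ge t_0$.

By \eqref{t0}, $N(t_0)\le C$. By \eqref{balance}, $e^{-t/\e}N'$ is nondecreasing. So either $N'\le0$ everywhere, which proves the lemma, or $N(t)\to\infty$ as $t\to\infty$. We exclude the second case, for fixed $\e$.

Let $j\ge3$, let $\zeta$ be a translate of a fixed cutoff function, equal to $1$ on $[j,j+1]$ and supported in $(j-1,j+2)$, and put $\chi=\zeta^4$. Multiply the second equation in \eqref{sys} by $\chi U_x$, integrate by parts, and use the first equation:
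\[
\iint\chi\,\sigma'(U)U_x^2=\iint(U_t-\e U_{tt})\big((\chi U)_t+\e(\chi U)_{tt}\big).
\]
Since $|\chi'|+|\chi''|\le C\zeta^2$, Young's inequality gives
\[
\iint\chi\,(U_x^2+U_{tt}^2)\le C(\e)\int_{j-1}^{j+2}\big(\|U\|^2+\|U_t\|^2\big)\,dt .
\]
By Lemma \ref{energy} the right side is bounded independently of $j$. As $V_x=U_t-\e U_{tt}$, there are $t_j\in[j,j+1]$ such that $Y(t_j)$ is bounded in $H^1(\R)$. Hence $N(t_j)$ is bounded.
\end{proof}

We now study the entropies themselves, assuming $(H1)$--$(H3)$. The map $u\mapsto z$ is a diffeomorphism of $\R$, and we use the Riemann invariants $r=v+z$, $s=v-z$ as coordinates. Put
\[
a=c^{1/2}\eta-c^{-1/2}q,\qquad b=c^{1/2}\eta+c^{-1/2}q,\qquad
\kappa(z)=\frac1{4c}\frac{dc}{dz}=\frac{\sigma''}{8c^3}.
\]
Then \eqref{pair} reads $q_r=-c\eta_r$, $q_s=c\eta_s$, or equivalently
\begin{equation}\label{dirac}
a_s=-\kappa b,\qquad b_r=\kappa a,\qquad\kappa=\kappa\Big(\frac{r-s}2\Big).
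\end{equation}
We call a continuous solution $\psi=(a,b)$ of \eqref{dirac} on $\R^2$ a \emph{wave}, and identify it with the corresponding pair $(\eta,q)$. Its \emph{trace} is the function $v\mapsto\psi(v,v)$. A \emph{test pair} is a wave whose trace is in $C_c^\infty(\R)$. Test pairs are smooth, and their $v$-derivatives are again test pairs.

The potential $\kappa$ has a bounded holomorphic extension to a strip. Indeed, by $(H3)$ and $\min c>0$, both $1/c$ and $\sigma''/c^3$ are bounded and holomorphic in a strip of the $u$-plane. The equation $du/dz=1/c(u)$ then extends $u(z)$ to a holomorphic map from a strip of the $z$-plane into that strip.

The next two lemmas remain true, with other constants, if the origin of the $(r,s)$-plane is moved. We shall use this freely.

\begin{lemma}\label{waves}
\emph{(i)} Every continuous function $\R\to\R^2$ is the trace of a unique wave, and
\[
|\psi(r,s)|\le C\,c^{1/2}\max\{|\psi(v,v)|:\ v\text{ between }r\text{ and }s\}.
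\]

\noindent\emph{(ii)} There is a unique wave with prescribed continuous data $a(\cdot,0)$ and $b(0,\cdot)$. Its value at $(r,s)$ depends only on the data between $0$ and $r$, and between $0$ and $s$, respectively. If the data have polynomial growth, so does the wave.

\noindent\emph{(iii)} Let $G$ be the wave with $a(r,0)=0$ and $b(0,s)=\kappa(-s/2)$, and let $\gamma$ be its trace. For every $\delta>0$, $\gamma$ extends holomorphically to a strip around $\R$ in which $|\gamma(v)|\le Ce^{\delta|v|}$.
\end{lemma}

\begin{proof}
In both (i) and (ii), integration along the characteristics gives a Volterra system. It is solved by Picard iteration, with the stated domains of dependence.

In the variables $(z,v)$ the system is
\begin{equation}\label{zv}
a_z=a_v+2\kappa b,\qquad b_z=-b_v+2\kappa a .
\end{equation}
Gronwall's lemma for $\max(|a|,|b|)$ gives (i), with the factor $\exp|\int_0^z2|\kappa||$. By $(H2)$ this factor is at most $Cc^{1/2}$.

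For the growth estimates, suppose that $A_\beta=-\varkappa B$ and $B_\alpha=\varkappa A$ on the square $0\le\alpha,\beta\le1$. Let $\varkappa$ be continuous and complex-valued with $|\im\varkappa|\le\mu$, and let $|A(\cdot,0)|,|B(0,\cdot)|\le L$. Then
\[
\partial_\alpha|B|^2+\partial_\beta|A|^2\le2\mu(|A|^2+|B|^2).
\]
Multiplying by $e^{-2\mu(\alpha+\beta)}$ and integrating, we bound the $L^2$ norms of $A(\cdot,1)$ and $B(1,\cdot)$ by $2Le^{2\mu}$. Integrating the equations along these two sides gives
\begin{equation}\label{square}
|A(1,1)|+|B(1,1)|\le CL\,(1+\max|\varkappa|)\,e^{2\mu}.
\end{equation}
For a wave $\psi$ and real $v$, apply this to $(A,B)=\psi(\alpha v,\beta v)$, with
\[
\varkappa=v\,\kappa\big((\alpha-\beta)v/2\big),\qquad\mu=0 .
\]
It shows that data of polynomial growth give a trace of polynomial growth. Together with (i), this completes (ii).

For (iii), use the same $\varkappa$ with complex $v$, $|\im v|<\omega$, and the data $A(\alpha,0)=0$, $B(0,\beta)=\kappa(-\beta v/2)$. The Picard series shows that $(A,B)(1,1)$ is holomorphic in $v$, and it equals $\gamma(v)$ for real $v$. Since $\kappa$ is real on $\R$ and has a bounded derivative near $\R$, we may take $\mu=C\omega(1+|v|)$. For small $\omega$, \eqref{square} gives the claim.
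\end{proof}

For $\delta>0$ let $\mathcal X_\delta$ be the Banach space of complex waves with finite norm $\sup_ve^{-\delta|v|}|\psi(v,v)|$. By Lemma \ref{waves}(i), moving the origin gives an equivalent norm. Let $\mathcal P$ be the space of real waves of polynomial growth, and
\[
\mathcal P^+_\xi=\{\psi\in\mathcal P:\psi=0\text{ for }r\le\xi\},\qquad
\mathcal P^-_\xi=\{\psi\in\mathcal P:\psi=0\text{ for }r\ge\xi\}.
\]

\begin{lemma}\label{key}
Assume that $\sigma$ is not affine, and let $\ell$ be a continuous linear functional on $\mathcal X_\delta$.

\noindent\emph{(i)} If $\ell$ vanishes on all the spaces $\mathcal P^+_\xi$, or on all the spaces $\mathcal P^-_\xi$, then it vanishes on some real wave in $\mathcal X_\delta$ with $\eta>0$ everywhere.

\noindent\emph{(ii)} If $\ell$ vanishes on $\mathcal P^+_\alpha$ and on $\mathcal P^-_\beta$ for some $\alpha<\beta$, then it vanishes on the constant pairs.
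\end{lemma}

\begin{proof}
Choose the origin so that $\kappa(0)\ne0$. Let $e_1,e_2$ be the standard basis of $\R^2$. The translates $G_\xi(r,s)=G(r-\xi,s-\xi)$ are waves. For $f\in C_c(\R)$ put
\[
\psi_f^+=f(r)e_1+\int_{-\infty}^rf(\xi)G_\xi\,d\xi,\qquad
\psi_f^-=f(r)e_1-\int_r^\infty f(\xi)G_\xi\,d\xi .
\]
The second component of $G_\xi$ equals $\kappa$ on the line $r=\xi$. Differentiation therefore shows that $\psi_f^\pm$ are waves. They have polynomial growth. For real $f$ we have $\psi_f^+\in\mathcal P^+_\xi$ if $f$ is supported in $[\xi,\infty)$, and $\psi_f^-\in\mathcal P_\xi^-$ if $f$ is supported in $(-\infty,\xi]$.

The same formulas make sense for $f(\xi)=e^{k\xi}$ with $\pm\re k>0$. They give waves $e^{kv}\Psi^\pm(z,k)$, where
\begin{align*}
\Psi^+(z,k)&=e^{kz}e_1+\int_{-z}^\infty e^{-k\tau}G(\tau+z,\tau-z)\,d\tau,\\
\Psi^-(z,k)&=e^{kz}e_1-\int_{-\infty}^{-z}e^{-k\tau}G(\tau+z,\tau-z)\,d\tau .
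\end{align*}
We record three properties. First, if $|\re k|<\delta$, then cutting off $f$ exhibits $e^{kv}\Psi^\pm$ as a limit in $\mathcal X_\delta$ of waves $\psi^\pm_{f_j}$ with $f_j\in C_c(\R)$.

Second, $\Psi^\pm(0,k)$ is holomorphic for $\pm\re k>0$. Since $\gamma(0)=\kappa(0)e_2$,
\begin{equation}\label{asym}
\Psi^\pm(0,k)=e_1+\frac{\kappa(0)}k\,e_2+o(1/k)\qquad\text{as }k\to\pm\infty .
\end{equation}

Third, $\Psi^\pm(z,k)\to0$ as $z\to\mp\infty$. By \eqref{zv}, the components of $\Psi=\Psi^\pm$ satisfy $\Psi_1'=k\Psi_1+2\kappa\Psi_2$ and $\Psi_2'=-k\Psi_2+2\kappa\Psi_1$. Hence
\[
\frac d{dz}\big(|\Psi_1|^2-|\Psi_2|^2\big)=2\re k\,|\Psi|^2 .
\]
It follows that for each $k$, either $\Psi^\pm(\cdot,k)\equiv0$ or
\begin{equation}\label{contr}
|\Psi_2^\pm(z,k)|<|\Psi_1^\pm(z,k)|\qquad\text{for all }z .
\end{equation}
By \eqref{asym}, the first alternative occurs only for a discrete set of $k$.

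To prove (i), take a real $k$ of the appropriate sign, with $0<|k|<\delta$, for which \eqref{contr} holds. Then $\ell$ vanishes on $e^{kv}\Psi^\pm$. For this wave $\eta=(a+b)/(2c^{1/2})$ has no zero, so it has a fixed sign.

To prove (ii), let $\Gamma(\xi)=\ell(G_\xi)$. The trace of $G_\xi$ is $\gamma(\cdot-\xi)$. By Lemma \ref{waves}(iii), $\xi\mapsto G_\xi$ extends to a holomorphic map from a strip into $\mathcal X_\delta$. Thus $\Gamma$ is real-analytic. Moreover,
\[
\ell(\psi_f^+)-\ell(\psi_f^-)=\int f(\xi)\Gamma(\xi)\,d\xi .
\]
The left side is zero when $f$ is supported in $(\alpha,\beta)$. Hence $\Gamma\equiv0$, and $\ell(\psi_f^+)=\ell(\psi_f^-)$ for every $f\in C_c(\R)$. Every such $f$ is the sum of a function supported in $(\alpha,\infty)$ and one supported in $(-\infty,\beta)$. So $\ell(\psi_f^\pm)=0$ for all $f\in C_c(\R)$.

For $|\re k|<\delta$ let $\ell_j(k)$ be the value of $\ell$ on the wave with trace $e^{kv}e_j$. The functions $\ell_1,\ell_2$ are holomorphic in this strip. By \eqref{contr}, the quotients $\rho^\pm(k)=\Psi_2^\pm(0,k)/\Psi_1^\pm(0,k)$ are holomorphic and bounded by $1$ in the half-planes $\pm\re k>0$, after removal of singularities. Since $\ell$ vanishes on $e^{kv}\Psi^\pm$,
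\[
\ell_1+\rho^\pm\ell_2=0\qquad\text{for }0<\pm\re k<\delta .
\]
Suppose $\ell_2\not\equiv0$. Then the meromorphic function $-\ell_1/\ell_2$ is bounded by $1$, and it joins $\rho^+$ and $\rho^-$ into a bounded entire function. This function is constant by Liouville's theorem. But $\rho^+(k)\sim\kappa(0)/k$ by \eqref{asym}, a contradiction. So $\ell_1\equiv\ell_2\equiv0$. Taking $k=0$ proves (ii), because constant pairs have constant traces.
\end{proof}

\section{Main Results}

We begin with the time interval on which no singularity has yet formed. The proof adapts the relative energy method \cite{Da1}.

\begin{theorem}\label{rate}
Assume $(H1)$, with $n\ge1$ arbitrary. Suppose that \eqref{E}, \eqref{B} has a compactly supported solution $\bar w\in C^3([0,T]\times\R^n)$. Then for every $T'<T$,
\[
\sup_{0\le t\le T'}\big(\|\partial_t(w_\e-\bar w)(t)\|+\|\nabla(w_\e-\bar w)(t)\|\big)\le C\e .
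\]
\end{theorem}

\begin{proof}
We may assume that $\e$ is small. Put $\bar Y=(\nabla\bar w,\bar w_t)$, $\Delta=Y-\bar Y$, $Z=D\eta_*(Y)$ and $H=D^2\eta_*(Y)$. Bars denote the same quantities at $\bar Y$. Let
\[
e=\eta_*(Y)-\eta_*(\bar Y)-\bar Z\cdot\Delta,\qquad R(t)=\int e\,dx .
\]
Treating the cases $|\Delta|\le1$ and $|\Delta|>1$ separately, we get from $(H1)$
\begin{gather*}
|\Delta|^2+|S-\bar S-D^2W(\bar U)(U-\bar U)|+|H^{-1/2}(H-\bar H)|^2\le Ce,\\
|H-\bar H|\le C(|\Delta|+e).
\end{gather*}
Differentiation gives
\begin{align*}
R'&=\int(Z-\bar Z)\cdot Y_t-\bar Z_t\cdot\Delta,\\
R''&=\int(Z-\bar Z)\cdot Y_{tt}+H\Delta_t\cdot\Delta_t+(H-\bar H)\bar Y_t\cdot(2\Delta_t+\bar Y_t)-\bar Z_{tt}\cdot\Delta .
\end{align*}
By \eqref{sys} and \eqref{E},
\[
\int(Z-\bar Z)\cdot(Y_t-\e Y_{tt})-\bar Z_t\cdot\Delta
=\int\nabla\bar V\cdot\big(S-\bar S-D^2W(\bar U)(U-\bar U)\big)\le CR .
\]
The last three terms of $R''$ add up to at least $-CR-CR^{1/2}$. Therefore
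\[
R'-\e R''\le C_1(R+\e^2)\qquad\text{on }(t_0,T).
\]
The function $y=e^{-2C_1t}(R+\e^2)$ then satisfies $(1-4C_1\e)y'-\e y''\le0$. We have $y(t_0)\le C\e^2$ by \eqref{t0}, and $y(T)\le C$ by \eqref{en}. The maximum principle gives
\[
\|Y(t)-\bar Y(t)\|^2\le CR(t)\le C\e^2+Ce^{-(T-t)/(2\e)},\qquad t_0\le t\le T .
\]
Since $w_t=KV$ and $\|V(t)\|\le C$ for $t\ge t_0$, the assertion follows on $[t_0,T']$. On $[0,t_0]$ it follows from \eqref{layer}.
\end{proof}

From now on $n=1$. For a probability measure $\nu$ on the $(u,v)$-plane we write $\langle\cdot\rangle$ for the integral with respect to $\nu$. Tartar's relation for two entropy pairs is
\begin{equation}\tag{$T$}\label{T}
\langle\eta\tilde q-\tilde\eta q\rangle=\langle\eta\rangle\langle\tilde q\rangle-\langle\tilde\eta\rangle\langle q\rangle .
\end{equation}

\begin{theorem}\label{young}
Assume $(H1)$--$(H3)$, with $\sigma$ not affine. Let $\nu$ be a probability measure with $\langle e^{\delta(|v|+|z|)}\rangle<\infty$ for some $\delta>0$. If \eqref{T} holds for all test pairs, then $\nu$ is a point mass.
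\end{theorem}

\begin{proof}
By Lemma \ref{waves}(i), every $\psi\in\mathcal X_{\delta/4}$ satisfies
\[
|\eta|+|q|\le C\,c\,e^{\delta(|v|+|z|)/4}\|\psi\|_{\mathcal X_{\delta/4}},
\]
and $c$ grows polynomially in $z$. So the map $L\psi=(\langle\eta\rangle,\langle q\rangle)$ and both sides of \eqref{T} are continuous on $\mathcal X_{\delta/4}$. Every element of $\mathcal P$ is a limit of test pairs in this space. Hence \eqref{T} holds on $\mathcal P$.

The spaces $L\mathcal P^+_\xi\subset\R^2$ decrease with $\xi$, and the spaces $L\mathcal P_\xi^-$ increase. Let
\[
\xi_+=\inf\{\xi:L\mathcal P_\xi^+=\{0\}\},\qquad\xi_-=\sup\{\xi:L\mathcal P_\xi^-=\{0\}\},
\]
with $\inf\emptyset=\infty$ and $\sup\emptyset=-\infty$. Lemma \ref{key}(i), applied to $\ell(\psi)=\langle\eta\rangle$, shows that $\xi_+>-\infty$ and $\xi_-<\infty$.

We claim that $\xi_+=\xi_-$. Otherwise choose $\alpha<\beta$ strictly between them. If $\xi_+<\xi_-$, then $L\mathcal P^+_\alpha=L\mathcal P^-_\beta=\{0\}$. If $\xi_-<\xi_+$, then $L\mathcal P^+_\xi$ and $L\mathcal P_\xi^-$ are both nonzero for $\alpha\le\xi\le\beta$. The left side of \eqref{T} vanishes for one wave in $\mathcal P_\xi^+$ and one in $\mathcal P^-_\xi$. So these two spaces are the same line, and by monotonicity this line does not depend on $\xi\in[\alpha,\beta]$. In either case some nonzero linear form $\lambda$ on $\R^2$ vanishes on $L\mathcal P^+_\alpha$ and on $L\mathcal P^-_\beta$. By Lemma \ref{key}(ii), $\lambda\circ L$ vanishes on the constant pairs. This is absurd, since $L$ is the identity on them.

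Thus there is $r_0\in\R$ such that $L$ vanishes on $\mathcal P^+_\xi$ for $\xi>r_0$ and on $\mathcal P^-_\xi$ for $\xi<r_0$. The reflection $v\mapsto-v$, $q\mapsto-q$ preserves \eqref{pair} and \eqref{T}, and turns $r$ into $-s$. So there is a number $s_0$ with the corresponding property for $s$. Move the origin to the point $P_0=(r_0,s_0)$.

Let $\psi=(a,b)$ be a real wave whose trace has compact support in $(\omega,\infty)$, where $\omega>0$. By Lemma \ref{waves}(i), $\psi\in\mathcal P$, and $\psi=0$ where $\max(r,s)\le\omega$. By Lemma \ref{waves}(ii), $\psi$ is the sum of the two waves in $\mathcal P$ with data $(a(\cdot,0),0)$ and $(0,b(0,\cdot))$. The first vanishes for $r\le\omega$ and the second for $s\le\omega$. Hence $L\psi=0$. The same argument applies to traces with compact support in $(-\infty,0)$.

By continuity, $L\psi=0$ for every $\psi\in\mathcal P$ with $\psi(P_0)=0$. Subtracting constant pairs, we get $\langle\eta\rangle=\eta(P_0)$ for every pair in $\mathcal P$. Apply this to $u$, $v$ and the strictly convex entropy $\eta_*$. Equality holds in Jensen's inequality, so $\nu$ is the point mass at $P_0$.
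\end{proof}

\begin{definition}
A continuous function $w$ on $[0,\infty)\times\R$ is an \textbf{entropy solution} of \eqref{E}, \eqref{B} if $Y=(w_x,w_t)$ belongs to $L^\infty(0,\infty;L^2)$ and to $L^m_{loc}$ for all $m<\infty$, and the following hold:

\noindent$(i)$ $w(0)=w_0$, and $Y(t)\to Y^0$ in $L^2$ as $t\to0$ outside a null set;

\noindent$(ii)$ $w_{tt}=\sigma(w_x)_x$ in the sense of distributions;

\noindent$(iii)$ $\eta(Y)_t+q(Y)_x\le0$ in the sense of distributions, for every entropy pair of polynomial growth with $\eta$ convex.
\end{definition}

\begin{theorem}\label{main}
Let $n=1$ and assume $(H1)$--$(H3)$. Every sequence $\e\to0$ has a subsequence along which $w_\e\to w$ locally uniformly on $[0,\infty)\times\R$, and
\[
\partial_tw_\e\to w_t,\qquad\partial_xw_\e\to w_x\qquad\text{in }L^m_{loc}((0,\infty)\times\R)\text{ for all }m<\infty .
\]
The limit $w$ is an entropy solution of \eqref{E}, \eqref{B}, and
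\[
\int\Big(\frac12w_t^2+W(w_x)\Big)\,dx\le\int\Big(\frac12w_1^2+W(w_0')\Big)\,dx\qquad\text{for a.a. }t>0 .
\]
\end{theorem}

\begin{proof}
We restore the index $\e$. By Lemmas \ref{reg} and \ref{energy}, $w_\e$ is bounded in $L^\infty(0,T;H^1)\cap W^{1,\infty}(0,T;L^2)$ for every $T$. So a subsequence converges locally uniformly to some $w$. By Lemma \ref{expo}, $Y_\e$ is bounded in every $L^m_{loc}((0,\infty)\times\R)$. After a further extraction it generates a Young measure $\nu_{t,x}$, with $\langle e^{\delta(|v|+|z|)}\rangle<\infty$ for a.a. $(t,x)$.

We show that $Y_\e$ converges strongly. If $\sigma$ is affine, this is contained in Theorem \ref{rate} and its proof. Otherwise let $(\eta,q)$ be a test pair. Lemma \ref{waves}(i), applied to this pair and its $v$-derivatives, gives
\[
|\eta|+|\eta_v|+|\eta_{vv}|\le C,\qquad|q|+|q_v|+|q_{vv}|\le Cc .
\]
By \eqref{pair}, $\eta_u=-q_v$, $\eta_{uv}=-q_{vv}$ and $\eta_{uu}=c^2\eta_{vv}$. Hence
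\[
|\partial_t\eta(Y_\e)|^2+|D^2\eta(Y_\e)\partial_tY_\e\cdot\partial_tY_\e|\le C\big(\sigma'(U_\e)|\partial_tU_\e|^2+|\partial_tV_\e|^2\big).
\]
By \eqref{diss}, the first term on the right of \eqref{balance} tends to $0$ in $H^{-1}_{loc}$, and the second is bounded in $L^1_{loc}$. The left side is bounded in $W^{-1,3}_{loc}$. Murat's lemma \cite{Mu} states that a sequence with these properties is relatively compact in $H^{-1}_{loc}$.

The div--curl lemma \cite{Ta} states that if two sequences $(\eta_j,q_j)$ and $(\tilde\eta_j,\tilde q_j)$ converge weakly in $L^2_{loc}$, and their divergences are relatively compact in $H^{-1}_{loc}$, then one may pass to the limit in $\eta_j\tilde q_j-\tilde\eta_jq_j$ in the sense of distributions. So \eqref{T} holds for a.a. $(t,x)$, for any two given test pairs. Take a countable family of test pairs whose traces are uniformly dense in $C_c(\R)$. By Lemma \ref{waves}(i), for a.a. $(t,x)$ the relation then holds for all test pairs. By Theorem \ref{young}, $\nu_{t,x}$ is a point mass. Hence $Y_\e$ converges in every $L^m_{loc}$.

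By \eqref{diss}, $\partial_tw_\e-V_\e\to0$ in $L^2_{loc}$. By Lemma \ref{expo}, $\partial_tw_\e=KV_\e$ is bounded in every $L^m_{loc}$. So the limit of $Y_\e$ is $(w_x,w_t)$, and the asserted convergence holds. Property $(i)$ and the energy inequality follow from \eqref{en}. Property $(ii)$ is the limit of \eqref{sys}. For convex $\eta$, \eqref{balance} gives $\eta(Y_\e)_t+q(Y_\e)_x\le\e\,\eta(Y_\e)_{tt}$, and $(iii)$ follows in the limit.
\end{proof}

\section{Some Comments}

a. \textbf{Existence for the hyperbolic problem.} Theorem \ref{main} contains a global existence theorem for \eqref{E} with large data. It applies to every polynomial stress with $\sigma'>0$, however often $\sigma''$ changes sign. Theorem \ref{young} does not refer to the approximation used. It can be applied to any other scheme that provides an exponential moment and Tartar's relation.

\medskip
\noindent b. \textbf{One inflection point.} Let $W\in C^\infty(\R)$ satisfy $(H1)$, and suppose that $u\sigma''(u)>0$ for $u\ne0$. Then Theorem \ref{main} holds without $(H3)$. Indeed, the proof of Lemma \ref{expo} now works for every $k>0$, and gives $N(t)\le N(t_0)\le Ce^{Ck}$. Taking $k$-th roots and using \eqref{phi}, we find that $Y_\e$ is bounded in $L^\infty$ for $t\ge\e$, uniformly in $\e$. Then \eqref{T} holds for all entropy pairs. For such $\sigma$, DiPerna \cite{DP} proved that a compactly supported probability measure with this property is a point mass. His theorem takes the place of Theorem \ref{young}.

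\medskip
\noindent c. \textbf{Convergence of the whole family.} Theorem \ref{rate} needs no subsequence. It covers all times whenever the classical solution is global, and its proof applies unchanged to vector-valued $w$.

\medskip
\noindent d. \textbf{What remains open.} After shocks have formed we obtain convergence only along subsequences, as in \cite{ST1}, and we do not prove uniqueness of the limit. For $n\ge2$ we prove nothing beyond the first singularity. The degenerate energy $|u|^p/p$ is not covered, since we need $\sigma'>0$.

\section{Oscillating solutions for a non-analytic stress}

Time-periodic solutions for special stress laws were found by Greenberg and Rascle \cite{GR}. The following construction shows that in Theorem \ref{young} hypothesis $(H3)$ cannot be replaced by any finite degree of smoothness, even if $\sigma''$ has only finitely many zeros.

\begin{proposition}
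For every $m\ge1$ there is $W\in C^{m+3}(\R)$ satisfying $(H1)$ and $(H2)$, such that $\sigma''$ has finitely many zeros and the system $u_t=v_x$, $v_t=\sigma(u)_x$ has a nonconstant, Lipschitz continuous, doubly periodic solution.
\end{proposition}

\begin{proof}
For $\kappa\in C^m[-1,1]$ let $(a,b)$ solve \eqref{dirac} on the square $|r|,|s|\le1$, with $a(r,-1)=1$ and $b(-1,s)=0$. This solution is of class $C^m$ and depends smoothly on $\kappa$. The same is true of its derivative in the direction $\partial_v=\partial_r+\partial_s$. Indeed, that derivative solves \eqref{dirac} with the data $-\kappa b$ on $s=-1$ and $\kappa a$ on $r=-1$. Since $b_s=\partial_vb-\kappa a$, the map $\Phi(\kappa)=b(1,\cdot)$ is smooth from $C^m[-1,1]$ to $C^{m+1}[-1,1]$. We have $\Phi(0)=0$ and
\[
(\Phi'(0)\kappa)(s)=2\int_{y-1}^y\kappa(z)\,dz,\qquad y=\frac{1-s}2 .
\]
This operator has a bounded right inverse. To solve $\int_{y-1}^y\kappa=g(y)$, apply to $g$ a bounded extension operator whose values are supported in a fixed interval, and take $\kappa(z)=\sum_{j\ge0}g'(z-j)$. The kernel of $\Phi'(0)$ contains $\cos2\pi z$. By the implicit function theorem, for small $\mu>0$ there is
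\[
\kappa=\mu\cos2\pi z+O(\mu^2)\quad\text{in }C^m[-1,1],\qquad\text{with }\Phi(\kappa)=0 .
\]
This function has four zeros. Define $c=\exp(4\int_0^z\kappa)$, $u=\int_0^zc^{-1}$ and $\sigma'(u)=c^2$. Extend $\sigma$ to $\R$ so that $(H1)$ and $(H2)$ hold and $\sigma''$ has finitely many zeros.

We now have a solution $(a,b)=(1,0)+O(\mu)$ of \eqref{dirac} on the square, with $b=0$ on both sides $r=\pm1$. Its mirror image $(\tilde a,\tilde b)(r,s)=(b,a)(-s,-r)$ is a solution with $\tilde a=0$ on $s=\pm1$. By \eqref{dirac}, the $\R^2$-valued form
\[
\omega=\big(c^{-1/2}(a\,dr+b\,ds),\ c^{1/2}(a\,dr-b\,ds)\big)
\]
is closed. So is the form $\tilde\omega$ built in the same way from $(\tilde a,\tilde b)$.

Let $\tau:\R\to[-1,1]$ be the $4$-periodic sawtooth function with slopes $\pm1$. Pull both forms back to the $(\alpha,\beta)$-plane by $r=\tau(\alpha)$, $s=\tau(\beta)$, and put
\[
\Omega=\tau'(\alpha)\,\omega+\tau'(\beta)\,\tilde\omega .
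\]
This form is closed in each cell on which $\tau'(\alpha)$ and $\tau'(\beta)$ are constant. Its tangential component is continuous across the cell boundaries, because $b=0$ on $r=\pm1$ and $\tilde a=0$ on $s=\pm1$. Hence $\Omega=(dt,dx)$ for a Lipschitz map $(\alpha,\beta)\mapsto(t,x)$. The form $\Omega$ is doubly periodic and equals $(d\alpha+d\beta,\,d\alpha-d\beta)+O(\mu)$. For small $\mu$ the map is therefore a bi-Lipschitz homeomorphism of the plane, and $r,s$ are doubly periodic Lipschitz functions of $(t,x)$. Finally, $x_\alpha=c\,t_\alpha$ and $x_\beta=-c\,t_\beta$. So $r_t-cr_x=0$ and $s_t+cs_x=0$ almost everywhere, which is the required system.
\end{proof}

If $Y$ is this solution, the functions $Y(jt,jx)$, $j=1,2,\dots$, conserve every entropy. Their Young measure is the distribution of $Y$ over a period cell. It has compact support and satisfies \eqref{T} by the div--curl lemma, but it is not a point mass. The example concerns Theorem \ref{young} only. It does not decide whether the minimizers converge for such a stress.

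\end{document}
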